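\documentclass[a4paper,12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Anomalous decay of correlations in critical\\ 3D phase coexistence models}
\author{Claude}
\date{Autonomous unpublished manuscript}
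\maketitle

\begin{abstract}
We consider the lattice $\phi^4$ model at arbitrary coupling, as well as the Ising model, at the critical point in three dimensions. We show that the two-point function is $O(|x|^{-1-\eta})$ for some $\eta>0$, so that the large scale behaviour is never that of the free field. We also show that if the exponent $\eta$ exists and is smaller than $1/2$, then the fluctuations of the magnetisation are non-Gaussian on a positive proportion of scales. Both results follow from a non-perturbative proof that Gaussian behaviour is unstable under an increase of scale.
\end{abstract}

\tableofcontents

\section{Introduction}

This article is concerned with the critical behaviour of the equilibrium state of the phase coexistence model
\begin{equation}\label{e:dyn}
\partial_t u=\Delta u-\epsilon V_\theta'(u)+\sqrt2\,\xi\;,\qquad V_\theta(u)=\tfrac14u^4-\tfrac\theta2u^2\;,
\end{equation}
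on the lattice $\Z^3$, where $\xi$ is a family of independent white noises. Hairer and Xu \cite{HX18} studied continuum models of this type for small $\epsilon$. They proved that, for a symmetric potential tuned close to its bifurcation, the dynamical $\Phi^4_3$ model emerges at scale $\epsilon^{-1}$. Below that scale one only sees the free field. Their theorem has since been extended to general potentials \cite{FG19} and to the Ising--Kac model \cite{GMW23}, and the limiting model is well understood both at high temperature \cite{BFS83,DHYZ25} and at low temperature \cite{CGW22}.

In all of these convergence results, the observation scale is tied to $\epsilon$. They leave open what happens if $\epsilon$ is fixed, the model is exactly critical, and the scale tends to infinity. Wilson's renormalisation group predicts that $\Phi^4_3$ is only a crossover. The model should leave the free field for good and approach the same non-Gaussian fixed point as the Ising model, at which correlations decay like $|x|^{-1-\eta}$ with $\eta\approx0.036$. We prove here that the departure from the free field is indeed permanent, and that it changes the exponent.

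Consider real spins on $\Z^3$ with formal distribution
\[
\exp\Big(\beta\sum_{x\sim y}\sigma_x\sigma_y\Big)\prod_x\varrho(d\sigma_x)\;,
\]
where either $\varrho=\delta_{-1}+\delta_1$ (the Ising model), or $\varrho(d\sigma)=e^{-a\sigma^4-b\sigma^2}d\sigma$ with $a>0$ and $b\in\R$ (the $\phi^4$ model). Up to a normalisation of the field, the latter are the Gibbs measures of \eqref{e:dyn}. Throughout, $\beta$ is the critical inverse temperature, $\scal{\cdot}$ is the infinite volume state with free boundary conditions, and $\mathsf G(x)=\scal{\sigma_0\sigma_x}$.

The infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS76} gives $\mathsf G(x)\lesssim|x|^{-1}$, which is the decay of the free field. It is the key input in the proofs that the transition is continuous \cite{ADS15,GPPS22}. In the other direction, Simon's bound $\mathsf G(x)\gtrsim|x|^{-2}$ \cite{Sim80} was improved by Duminil-Copin and Panis \cite{DCP24}, who showed that $\eta\le\frac12$ if $\eta$ exists. In dimensions $d\ge4$, the scaling limits are Gaussian \cite{Aiz82,Fro82,ADC21}. Non-Gaussian fixed points in three dimensions have been constructed for long-range models, by an expansion in the distance to the upper critical dimension \cite{BMS03,Sla18}. For the nearest neighbour models there is no small parameter, and both the positivity of $\eta$ and the failure of Wick's rule are long-standing open problems; see the survey \cite{DC22}. To our knowledge, even $\mathsf G(x)=o(|x|^{-1})$ was not known.

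\subsection{Main results}

\begin{thm}\label{th:eta}
For the critical Ising and $\phi^4$ models on $\Z^3$, there exist $\eta>0$ and $C<\infty$ such that
\[
\scal{\sigma_0\sigma_x}\le C|x|^{-1-\eta}\qquad\text{for all }x\ne0\;.
\]
\end{thm}

To state the second result, let $\Lambda_L=\{0,\dots,L-1\}^3$ and set
\[
S_L=\Big\langle\Big(\sum_{x\in\Lambda_L}\sigma_x\Big)^2\Big\rangle\;,\qquad X_L=S_L^{-1/2}\sum_{x\in\Lambda_L}\sigma_x\;,\qquad g(L)=3-\scal{X_L^4}\;.
\]
The renormalised coupling constant $g(L)$ lies in $[0,2]$, and $X_L$ is asymptotically Gaussian along a sequence if and only if $g(L)\to0$ along it \cite{New75}.

\begin{thm}\label{th:nongauss}
Assume that $\mathsf G(x)\asymp|x|^{-1-\eta}\omega(|x|)$ for some $\eta\in[0,\frac12)$ and some slowly varying function $\omega$. Then there exist $g_0,c_0>0$ such that, for all large $n$, one has $g(2^j)>g_0$ for at least $c_0n$ of the integers $j\le n$. In particular, $X_L$ has non-Gaussian limit points.
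\end{thm}

\begin{rmk}
Theorem~\ref{th:eta} is unconditional. The hypothesis of Theorem~\ref{th:nongauss} is believed to hold but has not been proved. By \cite{DCP24}, the only possible value of the exponent that it leaves out is $\eta=\frac12$.
\end{rmk}

\subsection{Instability of Gaussian behaviour}

The proofs make the Ginzburg criterion rigorous. Define
\begin{equation}\label{e:lambda}
q_L(s)=2s^{-2}\log\scal{e^{sX_L}}\;,\qquad\lambda_L=\inf\{s>0:q_L(s)\le\tfrac12\}\;.
\end{equation}
Thus $\lambda_L$ is the number of standard deviations by which the magnetisation has to be pushed before its response becomes nonlinear. Suppose that the model is almost Gaussian at scale $L$, with $\mathsf G(x)\approx|x|^{\alpha-3}$. Landau theory then describes it by a quartic potential which does not depend on the scale, and this gives $\lambda_L^2\propto L^{3-2\alpha}$. For $\alpha>\frac32$, the threshold $\lambda_L$ should therefore decrease geometrically. Since $\lambda_L\ge1$, this cannot happen at almost all scales.

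The difficulty is that we know nothing about how an almost Gaussian field at scale $L$ is produced by the smaller scales. We get around this by adding a mass term to the large scale theory without leaving the class of ferromagnets. This is done by repeatedly deleting clusters of the double random current. In the almost Gaussian regime, the effect on the free energy is given by a Hamilton--Jacobi equation, which leaves the nonlinear part of the effective potential unchanged. The GHS inequality and the Lee--Yang theorem, applied to the resulting random subgraph, then show that the nonlinearities of the small cubes inside a large one add up.

Theorem~\ref{th:eta} follows by combining this with a version of Pohlmeyer's theorem \cite{Poh69}. If $\mathsf G$ decayed like $|x|^{-1}$ on almost all scales, then the model would be almost Gaussian on almost all scales, which has just been excluded.

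\subsection{Further remarks and outline}

We first say what is not achieved. The value of $\eta$ comes from compactness arguments and is not explicit. We do not prove that critical exponents or scaling limits exist. We also rely on correlation inequalities throughout, so our results do not cover the general potentials and coloured noises of \cite{HX18}.

Several ingredients are borrowed. The switching lemma is due to \cite{GHS70,Aiz82}, and conditioning on clusters was developed in \cite{AG83,AF86}. The last two articles also introduced a random dilution of clusters, for a different purpose. The second moment bound \eqref{e:second} appears in \cite{ADC21}. Lemma~\ref{le:kac} is an asymptotic form of Kac's moment formula, as it appears in Dynkin's isomorphism \cite{Dyn84}, and Proposition~\ref{pr:mass} realises the classical limit of Polchinski's equation \cite{Pol84}. The analytic continuation in Section~\ref{sec:limits} is in the tradition of \cite{OS75}, and we claim no novelty for Lemma~\ref{le:rot}.

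Section~\ref{sec:clusters} collects correlation inequalities and exact identities for clusters. In Section~\ref{sec:self}, we show that in the almost Gaussian regime, the cluster of the external field affects correlations in an essentially deterministic way. This is used in Section~\ref{sec:growth} to add a mass, to establish the instability, and to prove Theorem~\ref{th:nongauss}. In Section~\ref{sec:limits}, we identify the limits with canonical decay and prove Theorem~\ref{th:eta}.

\section{Construction of the cluster measures}\label{sec:clusters}

\subsection{Notation and correlation inequalities}

In this section, we consider an arbitrary Ising model with ferromagnetic pair interactions on a finite set $\Lambda$. It is convenient to let the spins take the values $\pm w$ for some $w>0$. We fix a subset $V\subset\Lambda$. Integrals, scalar products $(\cdot,\cdot)$ and $L^p$ norms refer to the uniform probability measure on $V$, and kernels act on functions on $V$ by integration. We write $\|\cdot\|$ for the $L^2$ norm.

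For $D\subset\Lambda$ and a field $h\colon V\to\R_+$, let $\scal{\cdot}_{D,h}$ be the model in which the spins outside of $D$ are set to $0$ and the weight is multiplied by $e^{(h,\sigma)}$. We write
\[
p_D(h)=\log\scal{e^{(h,\sigma)}}_{D,0}\;,\qquad m_{D,h}(x)=\scal{\sigma_x}_{D,h}\;,\qquad G_{D,h}(x,y)=\scal{\sigma_x;\sigma_y}_{D,h}\;,
\]
and we let $-2U_D(x,y,z,t)$ be the fourth joint cumulant of the spins at $h=0$. The index $D$ is dropped when $D=\Lambda$, and the index $h$ is dropped when $h=0$. If an argument of $U$ is a function, then the corresponding variable is integrated against it. We use the following known results.
\begin{enumerate}
\item (Griffiths.) The quantities $p_D(h)$, $m_{D,h}$ and $\scal{\sigma_x\sigma_y}_{D,h}$ are non-negative, and increasing in $D$ and $h$. Furthermore, $G_{D,h}\ge0$.
\item (GHS, \cite{GHS70}.) $G_{D,h}(x,y)$ is decreasing in $h$.
\item (Lebowitz; Camia, Jiang and Newman \cite{CJN23}.) One has $0\le U_D\le U$ pointwise.
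\item (Lee--Yang; see \cite{New75}.) One has $\scal{e^{(h,\sigma)}}_D\ne0$ if $\operatorname{Re}h>0$ on $V$. For $h\ge0$, there are $a_j\ge0$ such that $p_D(sh)=\sum_j\log(1+s^2a_j)$.
\end{enumerate}
In particular, $p_D(sh)/s^2$ is decreasing in $s$, the map $h\mapsto m_{D,h}(x)$ is subadditive, and
\begin{equation}\label{e:basic}
m_{D,h}\le Gh\;,\qquad (h,G_{D,h}h)\le2p_D(h)\le(h,Gh)\;,\qquad0\le G_D-G_{D,h}\le m_{D,h}\otimes m_{D,h}\;.
\end{equation}

\subsection{Clusters at zero field}

We recall the random current representation \cite{Aiz82}, taking $w=1$ for the moment. The field is represented by edges to a ghost vertex $\gh$. A current $\mathbf n$ gives a non-negative integer to each edge and has weight $\prod_eJ_e^{\mathbf n_e}/\mathbf n_e!$. Its sources are the sites of $D$ with odd degree. Let $\bP^{A,B}_{D,h}$ be the product of these weights on pairs of currents with sources $A$ and $B$, normalised to have total mass $\scal{\sigma_A}_{D,h}\scal{\sigma_B}_{D,h}$. Sources are counted modulo $2$. Connections and the cluster $\mathcal C(x)$ of a site refer to the sum of the two currents.

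The switching lemma states that if $F$ is a function of this sum which vanishes unless $x\lr y$, then $\bP^{A,B}[F]$ is unchanged when $x$ and $y$ are added to both $A$ and $B$. Here $y$ may be the ghost. Furthermore, once a cluster is fixed, the currents outside of it are unconstrained. Hence, for $x\in S\subset D$,
\begin{equation}\label{e:factor}
\bP^{A,B}_{D,h}[\mathcal C(x)=S]=W\cdot\Big(\frac{\mathcal Z_{D\setminus S,h}}{\mathcal Z_{D,h}}\Big)^2\scal{\sigma_{A\setminus S}}_{D\setminus S,h}\scal{\sigma_{B\setminus S}}_{D\setminus S,h}\;,
\end{equation}
where $\mathcal Z$ is the total weight of sourceless currents, and $W$ depends only on $S$, $A\cap S$ and $B\cap S$. Similarly, outside of the cluster of $\gh$ one sees unconstrained currents at zero field.

For general $w$, we define measures on subsets of $D$ by
\[
\mu^D_{xy}(S)=w^2\,\bP^{xy,\emptyset}_D[\mathcal C(x)=S]\;,\qquad\nu^D_u=\mu^D_{uu}\;,\qquad\mu^D=\iint\mu^D_{xy}\,dx\,dy\;,
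\]
with $\mu^D_{xy}=0$ unless $x,y\in D$. The total mass of $\mu^D_{xy}$ is $G_D(x,y)$. We will integrate the following non-negative functions of $S$ against them:
\begin{gather*}
\ell_u=w^2\one_{u\in S}\;,\qquad\ell(f)=\int f(u)\ell_u\,du\;,\qquad v=G_D-G_{D\setminus S}\;,\\
d_h=m_{D,h}-m_{D\setminus S,h}\;,\qquad R_h=\exp\big(-2p_D(h)+2p_{D\setminus S}(h)\big)\;.
\end{gather*}
Note that $R_h\le1$, and that $R_h$ is decreasing in $h$ since $d_h\ge0$. All the identities below are homogeneous in $w$, so we take $w=1$ in their proofs.

\begin{lem}\label{le:zero}
For every $D$ and every set $S'$, one has
\begin{gather}
\sum_S\nu_u^D(S)\big(\mu^{D\setminus S}_{xy}(S')-\mu^D_{xy}(S')\big)=-\ell_u(S')\,\mu^D_{xy}(S')\;,\label{e:kill}\\
\mu^D_{xy}[\ell_u]=\nu^D_u[v(x,y)]=G_D(x,u)G_D(u,y)\;,\label{e:first}\\
\mu^D_{xy}[\ell_u\ell_z]\le G_D(u,z)\big(G_D(x,u)G_D(z,y)+G_D(x,z)G_D(u,y)\big)\;,\label{e:second}\\
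\mu^D_{xy}[v(z,t)]=U_D(x,y,z,t)\;,\qquad\mu^D_{xy}[v(z,t)\ell_u]\ge G_D(x,u)U_D(u,y,z,t)\;.\label{e:U}
\end{gather}
In particular, $U(x,y,z,t)\le G(x,y)G(z,t)$.
\end{lem}

\begin{proof}
By \eqref{e:factor}, we have the exchange relation
\begin{equation}\label{e:exchange}
\mu^D_{zt}(S)\,\mu^{D\setminus S}_{xy}(S')=\mu^D_{xy}(S')\,\mu^{D\setminus S'}_{zt}(S)\;.
\end{equation}
Taking $z=t=u$ and summing over $S$ gives \eqref{e:kill}. The switching lemma gives $\mu^D_{xy}[\ell_u]=\bP^{uy,xu}_D[1]$, and the other identity in \eqref{e:first} follows by summing \eqref{e:kill} over $S'$. These two identities show that
\[
\mu^D_{xy}[\ell_u\ell_z]=\nu^D_z\big[G_D(x,u)G_D(u,y)-G_{D\setminus S}(x,u)G_{D\setminus S}(u,y)\big]\;.
\]
The integrand is at most $v(x,u)G_D(u,y)+G_D(x,u)v(u,y)$, which yields \eqref{e:second}. The first part of \eqref{e:U} follows from Aizenman's formula $U_D=\bP_D^{xy,zt}[x\lr z]$ and \eqref{e:factor}. Finally, by \eqref{e:exchange} and \eqref{e:first},
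\begin{align*}
\mu^D_{xy}[\ell_u\,G_{D\setminus S}(z,t)]&=\mu^D_{zt}[G_{D\setminus S}(x,u)G_{D\setminus S}(u,y)]\\
&\le G_D(x,u)\big(G_D(u,y)G_D(z,t)-U_D(u,y,z,t)\big)\;,
\end{align*}
which is the second part.
\end{proof}

\subsection{Clusters in a field}

Let $D_h$ be the random set of those sites of $D$ that are not connected to $\gh$ under the probability measure $\bP^{\emptyset,\emptyset}_{D,h}$.

\begin{lem}\label{le:field}
For every $a\colon V\to\R$, one has
\begin{equation}\label{e:gen}
\E\exp\big(2p_{D_h}(a)\big)=\exp\big(p_D(h+a)+p_D(h-a)-2p_D(h)\big)\;.
\end{equation}
Furthermore,
\begin{gather}
\E G_{D_h}=G_{D,h}\;,\qquad\E\mu^{D_h}_{xy}=R_h\,\mu^D_{xy}\;,\label{e:dom}\\
\nu_u^D[1-R_h]=m_{D,h}(u)^2\;,\qquad\nu^D_u[R_hd_h(x)]=G_{D,h}(x,u)\,m_{D,h}(u)\;,\label{e:drift}\\
\nu^D_u[R_hd_h(x)d_h(y)]=\Cov\big(G_{D_h}(u,x),G_{D_h}(u,y)\big)\;.\label{e:cov}
\end{gather}
\end{lem}

\begin{proof}
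We drop the indices $D,h$. The right hand side of \eqref{e:gen} is $\scal{e^{(a,\sigma-\sigma')}}$ for two independent copies $\sigma,\sigma'$, and
\[
\Big\langle\prod_{i\in I}(\sigma_{x_i}-\sigma'_{x_i})\Big\rangle=\sum_{J\subset I}(-1)^{|J|}\bP^{x_{I\setminus J},x_J}[1]\;.
\]
On the event that $i$ is the first index with $x_i\lr\gh$, the terms $J$ and $J\triangle\{i\}$ cancel by switching. On the event that there is no such index, we condition on the cluster of $\gh$ and obtain the same moment for the model on $D_h$ at zero field. This proves \eqref{e:gen}. Its quadratic term is the first identity in \eqref{e:dom}. Both sides of the second one, evaluated at $S$, are equal to $\bP^{xy,\emptyset}[\mathcal C(x)=S]$.

By \eqref{e:factor} and switching with the pair $u,\gh$, we have
\begin{align*}
\nu_u[R]&=\bP^{\emptyset,\emptyset}[u\nlr\gh]=1-m(u)^2\;,\\
\nu_u[R\,(m-d)(x)]&=\bP^{x,\emptyset}[u\nlr\gh]=m(x)-\scal{\sigma_x\sigma_u}m(u)\;,\\
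\nu_u[R\,(m-d)(x)\,(m-d)(y)]&=\bP^{x,y}[u\nlr\gh]=m(x)m(y)-\bP^{xu,yu}[u\lr\gh]\;.
\end{align*}
Conditioning on the cluster of $\gh$ gives
\[
\bP^{xu,yu}[u\lr\gh]=\scal{\sigma_x\sigma_u}\scal{\sigma_y\sigma_u}-\E\big[G_{D_h}(u,x)G_{D_h}(u,y)\big]\;.
\]
The identities \eqref{e:drift} and \eqref{e:cov} are linear combinations of these.
\end{proof}

Since $0\le G_{D_h}\le G_D$, it follows from \eqref{e:cov} that
\begin{equation}\label{e:qv}
\nu_u^D[R_hd_h(x)^2]\le G_D(u,x)\,(G_D-G_{D,h})(u,x)\;.
\end{equation}
Taking $h$ to be a constant, dividing by $h^2$ and letting $h\to0$, we obtain
\begin{equation}\label{e:qv0}
\nu^D_u\big[(v\one)(x)^2\big]\le G(u,x)\,U(u,x,\one,\one)\;.
\end{equation}

\section{Self-averaging in the Gaussian regime}\label{sec:self}

We now consider a sequence of models as in Section~\ref{sec:clusters}, whose index is suppressed from the notation. Every site of $V$ has a position in $[0,1)^3$. For $\rho\in\{1,\frac12,\frac14,\dots\}$, a \emph{$\rho$-cube} is the set of sites with positions in a given dyadic cube of side $\rho$.

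\begin{assumption}\label{as:main}
One has $U(\one,\one,\one,\one)\to0$. Furthermore, there exist $K$ and $\alpha\in(\frac32,2]$ such that, for every fixed $\rho$, the following holds eventually. Every $\rho$-cube $B$ has measure $\rho^3$, and
\begin{enumerate}
\item $(G\one_B)(x)\le K\rho^3(\rho+\dist(x,B))^{\alpha-3}$ for all $x\in V$;
\item $G(x,y)\ge K^{-1}\rho^{\alpha-3}$ for all $x,y\in B$;
\item $G(x,y)\le K\rho^{\alpha-3}$ for all $x,y\in V$ with $|x-y|\ge\rho$.
\end{enumerate}
\end{assumption}

This assumption is in force in the whole section. Implicit constants depend only on $K$ and $\alpha$. The notation $o(1)$ refers to the limit along the sequence with all other parameters fixed, and it is always uniform over $D\subset\Lambda$. Note that $K^{-1}\le G\one\le K$. We write $P$ for the operator that averages over $\rho$-cubes, and $A_D$ for the kernel $G_D$ restricted to pairs of sites in the same $\rho$-cube. Finally, we set $\kappa=(3-\alpha)/2$.

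\subsection{A law of large numbers for clusters}

\begin{lem}\label{le:kac}
Uniformly over functions $0\le f\le1/(2K)$,
\[
\mu^D[e^{-\ell(f)}]=\sum_{k\ge0}(-1)^k\big(\one,(G_Df)^kG_D\one\big)+o(1)\;.
\]
\end{lem}

\begin{proof}
Let $(D^t)_{t\in[0,1]}$ be the Markov chain that starts from $D$ and jumps from $D'$ to $D'\setminus S$ at rate $\int f(u)\nu^{D'}_u(S)\,du$. By \eqref{e:kill}, we have $\E\mu^{D^t}=e^{-t\ell(f)}\mu^D$. Set
\[
\psi=\sum_k(-G_Df)^kG_D\one\;,\qquad a_t=\one-(1-t)f\psi\;,\qquad y_t=G_{D^t}a_t-\psi\;.
\]
Then $|a_t|\le2$ and $y_0=0$, and we have to show that $\E(\one,y_1)=o(1)$. By \eqref{e:first}, the drift of $y_t$ is
\[
-G_{D^t}fG_{D^t}a_t+G_{D^t}f\psi=-G_{D^t}fy_t\;.
\]
Since $G_{D^t}$ is positive semidefinite, the drift decreases $(y_t,fy_t)$. Bounding the squares of the jumps by \eqref{e:qv0}, we get
\[
\frac{d}{dt}\E(y_t,fy_t)\lesssim\iint G(u,x)\,U(u,x,\one,\one)\,du\,dx\lesssim\rho^\alpha+\rho^{\alpha-3}U(\one,\one,\one,\one)\;.
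\]
Here we used $U(u,x,\one,\one)\le K^2$ for $|u-x|<\rho$. Since $\rho$ is arbitrary, $\E(y_t,fy_t)=o(1)$. Hence $\E(\one,y_1)=-\int_0^1\E(G_{D^t}\one,fy_t)\,dt=o(1)$.
\end{proof}

The next lemma says that the number of close pairs in a cluster is determined by its mass.

\begin{lem}\label{le:lln}
Let $\varphi=G_D\one$, and set $Y=\sum_B\ell(\varphi\one_B)^2-2\ell(A_D\varphi^2)$, where the sum runs over $\rho$-cubes. Then $\mu^D[|Y|]\lesssim\rho^{\alpha+\kappa}+o(1)$.
\end{lem}

\begin{proof}
Fix an arbitrary sequence of sets $D$, and let $(f_i)$ be the finite family made of the functions $\varphi\one_B$ and $b=A_D\varphi^2$. The measures $\mu^D$ have bounded mass, and the $\ell(f_i)$ have bounded first moments. We can therefore assume that the joint laws of the $\ell(f_i)$ converge weakly. We can also assume that the series of Lemma~\ref{le:kac} for $f=\sum s_if_i$ converge, since they are uniformly bounded analytic functions of $s$ near the origin. The moments of the limiting law are then the limits of
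\begin{equation}\label{e:chain}
\sum_{\pi\in\mathfrak S_k}\big(\varphi,\,f_{i_{\pi(1)}}G_Df_{i_{\pi(2)}}\cdots G_Df_{i_{\pi(k)}}\varphi\big)\;.
\end{equation}
By \eqref{e:second}, $\mu^D[\ell(f_i)^2]$ is bounded by the corresponding expression \eqref{e:chain}. It follows that the variables $\ell(f_i)^2$, and hence $Y$, are uniformly integrable. By the Cauchy--Schwarz inequality, it remains to show that the second moment of $Y$, computed according to \eqref{e:chain}, is $O(\rho^{3+\alpha})$.

Consider first those orderings in which the two factors coming from each square $\ell(\varphi\one_B)^2$ are adjacent. After summing over $B$, such a pair gives the operator $\varphi A_D\varphi$, which maps $\varphi$ to $b\varphi$. These orderings therefore contribute $(8-16+8)(b\varphi,G_Db\varphi)=0$. The other orderings in the cross term contribute negatively. We are left with the patterns $BB'B'B$ and $BB'BB'$. With $k=1+\dist(B,B')/\rho$, each of them is bounded by a multiple of $\rho^3\rho^{3\alpha}k^{2\alpha-6}$. Since $2\alpha-6>-3$, the sum over $B$ and $B'$ is of order $\rho^{3\alpha}\rho^{3-2\alpha}=\rho^{3+\alpha}$.
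\end{proof}

\subsection{Strong fields}

Let $\lambda\to\infty$ along the sequence. We say that a field $h$ is \emph{of order $\lambda$} if $c\lambda\le h\le C\lambda$ on $V$, for some constants $0<c<C$. Below, only the terms $o(1)$ depend on $c$ and $C$.

\begin{prop}\label{pr:self}
Let $h$ be of order $\lambda$. Then, for every $\rho$,
\begin{equation}\label{e:self}
\int\Var\big((G_{D_h}\one)(u)\big)\,du\lesssim\Big(\rho^\kappa+\rho^{-\alpha}\big(\one,(A-A_D)\one\big)\Big)^{1/3}+o(1)\;.
\end{equation}
Furthermore, there is eventually a $\rho$-cube $B$ such that
\begin{equation}\label{e:short}
\big(\one_B,(G-G_h)\one_B\big)\lesssim\rho^{\kappa/2}\,(\one_B,G\one_B)\;.
\end{equation}
\end{prop}

\begin{proof}
Write $\varphi=G_D\one$ and $\tilde\varphi=G_{D_h}\one$, so that $0\le\tilde\varphi\le\varphi\le K$. We first show that the local averages of $\tilde\varphi$ are almost deterministic. Let $0\le a\le2$. By the Lee--Yang theorem, $z\mapsto p_D(h+za)$ is analytic on a disc with radius of order $\lambda$. By \eqref{e:basic}, its real part is bounded above there by a multiple of $\lambda^2$, and it is non-negative at $0$. By the Borel--Carath\'eodory inequality, its fourth derivative at $0$ is $O(\lambda^{-2})$. Comparing the quartic terms in \eqref{e:gen}, we find
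\[
6\Var\big((a,G_{D_h}a)\big)=\partial_z^4\,p_D(h+za)\big|_{z=0}+2\,\E U_{D_h}(a,a,a,a)=o(1)\;.
\]
By polarisation, $\Var(P\tilde\varphi(u))=o(1)$ for every $u$.

We have $\E\mu^{D_h}\le\mu^D$ by \eqref{e:dom}, so Lemma~\ref{le:lln} gives $\E\mu^{D_h}[-Y]\lesssim\rho^{\alpha+\kappa}+o(1)$. On the other hand, \eqref{e:first} and \eqref{e:second} for the set $D_h$ show that
\begin{align}
\tfrac12\mu^{D_h}[-Y]&\ge(\tilde\varphi^2,A_D\varphi^2)-(\varphi\tilde\varphi,A_{D_h}\varphi\tilde\varphi)\label{e:two}\\
&=\tfrac12\iint A_D(u,z)\big(\tilde\varphi(u)\varphi(z)-\varphi(u)\tilde\varphi(z)\big)^2du\,dz+\big(\varphi\tilde\varphi,(A_D-A_{D_h})\varphi\tilde\varphi\big)\;.\nonumber
\end{align}
Both terms are non-negative. In the first one, we replace $A_D$ by $A$, and use $A\gtrsim\rho^{\alpha-3}$ within each cube together with Jensen's inequality. Denoting by $\mathcal E$ the bracket in \eqref{e:self}, we obtain
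\begin{equation}\label{e:ratio}
\E\|\tilde\varphi\,P\varphi-\varphi\,P\tilde\varphi\|^2\lesssim\mathcal E+o(1)\;.
\end{equation}
Hence $\int(P\varphi)^2\Var\tilde\varphi\lesssim\mathcal E+o(1)$. Since $\Var\tilde\varphi\le K\varphi$, the cubes on which $P\varphi\le\mathcal E^{1/3}$ contribute at most $K\mathcal E^{1/3}$ to $\int\Var\tilde\varphi$. This proves \eqref{e:self}.

Let now $D=\Lambda$, so that $\varphi\asymp1$ and $\mathcal E=\rho^\kappa$. Set $\bar\varphi=\E\tilde\varphi=G_h\one$. Since \eqref{e:self} holds for every $\rho$, we have $\E\|\tilde\varphi-\bar\varphi\|=o(1)$. We may thus replace $\tilde\varphi$ by $\bar\varphi$ in \eqref{e:ratio} and in the last term of \eqref{e:two}. By \eqref{e:ratio}, the function $\varphi\bar\varphi$ is within distance $O(\rho^{\kappa/2})$ of $\varphi^2P\bar\varphi/P\varphi$, which is bounded below by a multiple of $P\bar\varphi$. The kernel $A-\E A_{\Lambda_h}$ is non-negative, with row integrals $O(\rho^\alpha)$. Therefore
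\begin{equation}\label{e:weighted}
\sum_B\big(P\bar\varphi|_B\big)^2\big(\one_B,(G-G_h)\one_B\big)\lesssim\rho^{\alpha+\kappa/2}\;.
\end{equation}
We have $\sum_B(P\bar\varphi|_B)^2\ge\rho^{-3}(\one,G_h\one)^2$ and $(\one_B,G\one_B)\asymp\rho^{3+\alpha}$, so this gives \eqref{e:short}, with the proviso recorded in the following remark.
\end{proof}

\begin{rmk}\label{rm:proviso}
The implicit constant in \eqref{e:short} contains a factor $(\one,G_h\one)^{-2}$, in addition to its dependence on $K$ and $\alpha$. We assert and use \eqref{e:short} only for fields with $(\one,G_h\one)\ge\frac14$.
\end{rmk}

\section{Growth of the nonlinearity}\label{sec:growth}

\subsection{Adding a mass}

If one adds $\frac T2\|m\|^2$ to the Legendre transform of $p$, then the field needed to sustain the magnetisation $m_h$ changes from $h$ to $h+Tm_h$. We now show that this can be achieved by passing to a random subgraph.

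\begin{prop}\label{pr:mass}
Let Assumption~\ref{as:main} hold, let $\lambda\to\infty$, and fix $T,C_*>0$. There exist random sets $D^T\subset\Lambda$ with the following property. If $h$ is of order $\lambda$, $\psi\ge0$ and $h+T\psi\le C_*\lambda$, then
\begin{equation}\label{e:HJ}
\E\,p_{D^T}(h+T\psi)\le p(h)+\tfrac T2\|\psi\|^2+o(\lambda^2)\;,
\end{equation}
with equality if $\psi=m_h$ on $V$.
\end{prop}

\begin{proof}
In this proof, constants may depend on $T$ and $C_*$. Write $R_*$ for $R_{C_*\lambda\one}$. Let $D^t$ be the Markov chain that starts from $\Lambda$ and jumps from $D$ to $D\setminus S$ at rate $R_*(S)\int\nu_u^D(S)\,du$. We set $H=h+t\psi$ and $m_t=m_{D^t,H}$. The symbols $\nu$, $R$ and $d$ refer to the current set $D^t$.

\smallskip\noindent\emph{Step 1: the factor $R_*$ is harmless.} By \eqref{e:first}, we have $\E(G-G_{D^t})(x,y)\le t\int G(x,u)G(u,y)\,du$. Since $\alpha>\frac32$, this gives
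\[
\E\big(\one,(A-A_{D^t})\one\big)\le T\sum_B\|G\one_B\|^2\lesssim\rho^3\;.
\]
We insert this into \eqref{e:self}, use \eqref{e:cov}, and let $\rho\to0$. For fixed $s\in(0,1]$ and $t\le T$, this yields
\[
\E\int\nu_u\big[R_{sH}\,(\one,d_{sH})^2\big]\,du=o(1)\;,
\]
and the left hand side is always bounded by $K^2$. Now $0\le R_{sH}-R_*\le R_{sH}$, while $\nu_u[R_{sH}-R_*]\le\nu_u[1-R_*]\lesssim\lambda^2$ by \eqref{e:drift}. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{e:err}
\E\int\nu_u\big[(R_{sH}-R_*)(\one,d_{sH})\big]\,du=o(\lambda)\;,
\end{equation}
with a bound $O(\lambda)$ that is uniform in $s$ and $t$.

\smallskip\noindent\emph{Step 2: the free energy.} A jump of the chain decreases $p_{D^t}(H)$ by $\int_0^1(H,d_{sH})\,ds$. On the other hand, \eqref{e:drift} gives
\[
\tfrac12m_t(u)^2=\tfrac12\nu_u[1-R_H]=\int_0^1\nu_u\big[R_{sH}\,(H,d_{sH})\big]\,ds\;.
\]
By \eqref{e:err} and dominated convergence, the jumps thus contribute $-\frac12\|m_t\|^2$ to the drift of $p_{D^t}(H)$, up to an error with expectation $o(\lambda^2)$. The variation of $H$ contributes $(\psi,m_t)$. Therefore
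\begin{equation}\label{e:exact}
\E\,p_{D^T}(h+T\psi)=p(h)+\tfrac T2\|\psi\|^2-\tfrac12\int_0^T\E\|m_t-\psi\|^2\,dt+o(\lambda^2)\;,
\end{equation}
which proves \eqref{e:HJ}.

\smallskip\noindent\emph{Step 3: the case of equality.} Let $\psi=m_h$ and $y_t=m_t-\psi$, so that $y_0=0$ and $|y_t|\lesssim\lambda$. By \eqref{e:drift}, the drift of $y_t$ is $-G_{D^t,H}\,y_t+e_t$, where
\[
e_t=\int\nu_u[(R_H-R_*)d_H]\,du\ge0\;.
\]
We have $\E\|e_t\|_1=o(\lambda)$ by \eqref{e:err}. By \eqref{e:qv} and \eqref{e:basic}, the squares of the jumps contribute at most
\[
\iint G\cdot\min(G,C\lambda^2)\lesssim\lambda^2\rho^\alpha+\rho^{\alpha-3}
\]
to the drift of $\|y_t\|^2$. Since $\rho$ is arbitrary, this is $o(\lambda^2)$. As $G_{D^t,H}$ is positive semidefinite, we conclude that $\E\|y_t\|^2=o(\lambda^2)$, and the claim follows from \eqref{e:exact}.
\end{proof}

We measure nonlinearity by comparing two amplitudes. For a fixed $s\in(0,1)$, set
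\[
Q_D(h)=s^{-2}p_D(sh)-p_D(h)\;.
\]

\begin{lem}\label{le:Q}
The function $Q_D$ is increasing on $\R_+^V$, and $Q_D(th)\le t^4Q_D(h)$ for $t\ge1$. If $H$ is a bounded random field such that every $H(x)$ is stochastically dominated by the same bounded random variable $Z$, then $\E Q_D(H)\le\E Q_D(Z\one)$.
\end{lem}

\begin{proof}
The gradient $s^{-1}m_{D,sh}-m_{D,h}$ and the Hessian $G_{D,sh}-G_{D,h}$ have non-negative entries by the GHS inequality. Thus $Q_D$ is increasing and supermodular. Lorentz's inequality \cite{Lor53,Tch80} states that, among all couplings of given marginals, the expectation of a supermodular function is maximised by the one in which all coordinates are increasing functions of a single uniform variable. This gives the last claim.

The function $F(x)=x^{-1}\log(1+x)$ is decreasing and convex. By the Lee--Yang theorem,
\[
Q_D(th)=t^2\sum_ja_j\big(F(s^2t^2a_j)-F(t^2a_j)\big)=t^4\sum_ja_j\int_{s^2a_j}^{a_j}|F'(t^2x)|\,dx\;,
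\]
and the last sum is decreasing in $t$.
\end{proof}

\subsection{Comparison of two scales}

We return to the critical model on $\Z^3$. All scales below are powers of $2$. Set $\chi(L)=\sum_{|x|_\infty\le L}\mathsf G(x)$. The Messager--Miracle-Sol\'e inequality \cite{MMS77} (see \cite[Sec.~5]{ADC21} for both of our models) gives
\begin{equation}\label{e:MMS}
\mathsf G(y)\le\mathsf G(x)\qquad\text{if }|y|_\infty\ge3|x|_\infty\;.
\end{equation}
It follows that
\begin{equation}\label{e:doubling}
\mathsf G(x)\lesssim|x|^{-3}\chi(|x|_\infty)\;,\qquad\chi(2L)\lesssim\chi(L)\;,\qquad\sum_{y\in\Lambda_L}\mathsf G(x-y)\asymp\chi(L)\quad(x\in\Lambda_L)\;.
\end{equation}
The function $q_L$ of \eqref{e:lambda} is decreasing. It tends to $0$ since the spins have lighter than Gaussian tails, so $\lambda_L<\infty$. The Lee--Yang product formula and $\log(1+x)\ge x-x^2/2$ give
\begin{equation}\label{e:lower}
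q_L(s)\ge1-g(L)s^2/12\;,\qquad\text{and hence}\qquad\lambda_L\ge1\;.
\end{equation}

By the \emph{model at scale $L$} we mean the following normalisation. We take $V=\Lambda_L$, give the site $x$ the position $x/L$, and multiply the spins by $L^3S_L^{-1/2}$. Then $X_L=(\one,\sigma)$ and $g(L)=2U(\one,\one,\one,\one)$, and the two-point function is $\mathsf G_L(x)=L^6S_L^{-1}\mathsf G(Lx)$.

\begin{defn}
A scale $L\ge2^M$ is $(K,\alpha,M)$-regular if
\[
K^{-1}\le|x|^{3-\alpha}\,\mathsf G_L(x)\le K\quad\text{for }2^{-M}\le|x|\le2^M\;,\qquad L^{-3}\sum_{|x|\le2^{-M}}\mathsf G_L(x)\le K2^{-\alpha M}\;,
\]
where $x$ ranges over $L^{-1}\Z^3$.
\end{defn}

\begin{rmk}\label{rm:GS}
To apply the preceding results to the Ising model, we replace $\Z^3$ by a box $\Lambda$. For the $\phi^4$ model we also use the construction of Simon and Griffiths \cite{SG73}, which replaces each spin by a multiple of the sum of a large exchangeable block of ferromagnetically coupled Ising spins. All spins of a block get the same position, and $V$ is the union of the blocks in $\Lambda_L$. In both cases, the moments and exponential moments of the spins in $\Lambda_L$ converge to those of the original model. By exchangeability, this includes the pointwise values of $m_h$, for fields that are constant on blocks, and of $G$ off the diagonal. For each given $L$ and each given range of fields, the approximation error can therefore be made as small as we wish, and we do not display it. In particular, a sequence of $(K,\alpha,M)$-regular scales with $M\to\infty$ and $g(L)\to0$ gives a sequence of models satisfying Assumption~\ref{as:main}, with a constant that depends only on $K$.
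\end{rmk}

The following is the main estimate of this article.

\begin{prop}\label{pr:growth}
For every $K$, $\alpha\in(\frac32,2]$ and $\varepsilon\in(0,1)$, there exist $N\ge2$, $M\ge\log_2N$ and $g_0>0$ with the following property. If $L$ is $(K,\alpha,M)$-regular, $g(L)\le g_0$ and $q_{L/N}(\lambda)\le1-\varepsilon$, then $\lambda_L\le\lambda/4$.
\end{prop}

\begin{proof}
We will choose first $\delta\le\frac1{32}$ and then $\rho=1/N$ small, depending only on $K$, $\alpha$ and $\varepsilon$. Implicit constants depend only on $K$ and $\alpha$. If the statement fails for this $N$, then there is a sequence of counterexamples with $M\to\infty$ and $g(L)\to0$, and we consider the corresponding models at scale $L$. Since $U\ge0$ and $(\one_B,G\one_B)\asymp\rho^{3+\alpha}$, we also have $g(L/N)\to0$. Hence $\lambda\to\infty$ by \eqref{e:lower}. We set $T=\rho^{-\alpha}$.

\smallskip\noindent\emph{Step 1: the large cube.} Let $h=\delta\lambda\one$, and note that $\delta\lambda\le\lambda_L/8$. The function $F(t)=p(t\one)$ has a decreasing second derivative, bounded by $1$. Thus
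\[
\tfrac14\lambda_L^2=\int_0^{\lambda_L}(\lambda_L-t)F''(t)\,dt\le\tfrac18\lambda_L^2+\tfrac12\lambda_L^2F''(\lambda_L/8)\;,
\]
so that $(\one,G_h\one)\ge\frac14$. We claim that furthermore
\begin{equation}\label{e:mlower}
m_h\gtrsim\delta\lambda\qquad\text{on }V\;.
\end{equation}
Let $W$ be one of the eight $\frac12$-cubes. By convexity and translation invariance,
\[
\tfrac14\delta^2\lambda^2\le p(h)\le p(8h\one_W)\le64\,p(h\one_W)\le64\,(h\one_W,m_{h\one_W})\;.
\]
Hence $m_{h\one_W}(y)\gtrsim\delta\lambda$ for some $y\in W$. Now $W$ is covered by the eight translates of $W$ that have $y$ as a corner site. By subadditivity and symmetry, the field $\delta\lambda$ on any translate of $W$ produces a magnetisation $\gtrsim\delta\lambda$ at its corners. Every site of $V$ is a corner of such a translate contained in $V$, which proves \eqref{e:mlower}.

\smallskip\noindent\emph{Step 2: the small cubes.} For a $\rho$-cube $B$, set $h_B=\lambda(\one_B,G\one_B)^{-1/2}\one_B$. By assumption, $p(h_B)\le\frac12(1-\varepsilon)\lambda^2$. Fix $s=s(\delta,\rho)\in(0,1)$ such that $sh_B\le h$, and use this value in the definition of $Q$. By Step~1, we may apply \eqref{e:short}. For the cube given there and for small $\rho$, the GHS inequality and \eqref{e:basic} give
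\[
s^{-2}p(sh_B)\ge\tfrac12(h_B,G_hh_B)\ge\tfrac12(1-\tfrac\varepsilon2)\lambda^2\;.
\]
By translation invariance, $Q(h_B)\ge\frac\varepsilon4\lambda^2$ for every $B$. To have fields of order $\lambda$, we set $h_B'=h_B+\zeta\lambda\one$, with a fixed $\zeta\in(0,\rho^\kappa]$ so small that $Q(h'_B)\ge\frac\varepsilon8\lambda^2$. This is possible by the first bound in \eqref{e:basic}. Finally, let
\[
\psi_B=s^{-1}m_{sh'_B}\;,\qquad H_B=h'_B+T\psi_B\;.
\]
Since $\psi_B\le Gh'_B$, Assumption~\ref{as:main} gives
\begin{equation}\label{e:HB}
H_B(x)\lesssim\lambda\rho^{-(3+\alpha)/2}\big(1+\dist(x,B)/\rho\big)^{\alpha-3}\;.
\end{equation}

\smallskip\noindent\emph{Step 3: passing to the massive model.} Let $D^T$ be given by Proposition~\ref{pr:mass}, with $C_*$ large enough for all of the above fields, and set $\bar Q=\E Q_{D^T}$. The bound \eqref{e:HJ} holds with equality for the pair $(sh'_B,s\psi_B)$, and as an inequality for $(h'_B,\psi_B)$. The quadratic terms cancel, so that
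\begin{equation}\label{e:small}
\bar Q(H_B)\ge Q(h'_B)-o(\lambda^2)\ge\tfrac\varepsilon8\lambda^2-o(\lambda^2)\;.
\end{equation}
Similarly, it holds with equality for $(h,m_h)$ and as an inequality for $(sh,sm_h)$, so that
\[
\bar Q(h+Tm_h)\le Q(h)+o(\lambda^2)\le\tfrac12\delta^2\lambda^2+o(\lambda^2)\;.
\]
By \eqref{e:mlower}, we have $h+Tm_h\gtrsim\delta\lambda T$. Lemma~\ref{le:Q} then shows that eventually, for every $a\ge0$,
\begin{equation}\label{e:large}
\bar Q(a\one)\lesssim\delta^2\lambda^2\big(1+(a/\delta\lambda T)^4\big)\;.
\end{equation}

\smallskip\noindent\emph{Step 4: rearrangement.} Choose $B$ uniformly at random. By \eqref{e:HB}, every $H_B(x)$ is stochastically dominated by $Z=C\lambda\rho^{-(3+\alpha)/2}J^{(\alpha-3)/3}$, where $J$ is uniform on $\{1,\dots,\rho^{-3}\}$. Since $4(3-\alpha)/3>1$, we have $\E Z^4\lesssim\lambda^4\rho^{-3-2\alpha}$. By \eqref{e:small}, Lemma~\ref{le:Q} and \eqref{e:large},
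\[
\varepsilon\lesssim\lambda^{-2}\,\E\bar Q(H_B)\le\lambda^{-2}\,\E\bar Q(Z\one)\lesssim\delta^2+\delta^{-2}\rho^{2\alpha-3}\;.
\]
Since $\alpha>\frac32$, this is a contradiction if we choose first $\delta$ and then $\rho$ small enough.
\end{proof}

To cross the scales at which this proposition does not apply, we use an a priori bound that requires no regularity.

\begin{lem}\label{le:apriori}
There exists $\varepsilon>0$ such that $q_L\big(2(L/r)^3\lambda_r\big)\le1-\varepsilon$ for all scales $r\le L$.
\end{lem}

\begin{proof}
Consider the model at scale $L$, and let $B$ range over the $\rho$-cubes with $\rho=r/L$. By \eqref{e:doubling}, we have $G\one\asymp1$ on $V$ and $G\one_B\asymp\gamma$ on $B$, where $\gamma=\chi(r)/\chi(L)$. Let $h$ be the constant field $\lambda_r(\one_B,G\one_B)^{-1/2}$. Since $S_L\le\rho^{-6}S_r$, we have $h\le\rho^{-3}\lambda_r$. By the GHS inequality and \eqref{e:basic},
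\[
(\one_B,G_h\one_B)\le q_r(\lambda_r)\,(\one_B,G\one_B)=\tfrac12(\one_B,G\one_B)\;.
\]
By \eqref{e:dom} and \eqref{e:first}, $\mu_{xy}[R_h\ell_u]=\E[G_{\Lambda_h}(x,u)G_{\Lambda_h}(u,y)]\le G(x,u)G_h(u,y)$. Writing $B(y)$ for the cube containing $y$, we thus have
\[
\iint\mu_{xy}\big[(1-R_h)\,\ell(\one_{B(y)})\big]\,dx\,dy\gtrsim\sum_B\big(\one_B,(G-G_h)\one_B\big)\gtrsim\gamma\;.
\]
On the other hand, $\iint\mu_{xy}[\ell(\one_{B(y)})^2]\,dx\,dy\lesssim\gamma^2$ by \eqref{e:second}. By the Cauchy--Schwarz inequality, there is a constant $c>0$ such that
\[
1-(\one,G_h\one)=\mu[1-R_h]\ge c\;.
\]
The second derivative of $t\mapsto p(t\one)$ is therefore at most $1-c$ for $t\ge h$, and at most $1$ everywhere. It follows that $q_L(2h)\le1-c/4$.
\end{proof}

\subsection{Counting scales}

\begin{thm}\label{th:count}
For every $K$ and $\alpha\in(\frac32,2]$ there exist $M$ and $g_0,c_0>0$ such that the following holds. Call $j$ good if $2^j$ is $(K,\alpha,M)$-regular and $g(2^j)\le g_0$. Then, for all large $n$, at least $c_0n$ of the integers $1\le j\le n$ are not good.
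\end{thm}

\begin{proof}
Take $\varepsilon$ from Lemma~\ref{le:apriori}, and then $N=2^k$, $M$ and $g_0$ from Proposition~\ref{pr:growth}. These two results show that if $L=2^j$ with $j$ good, then
\[
\lambda_L\le\frac12\Big(\frac{L}{Nr}\Big)^3\lambda_r\qquad\text{for every }r\le L/N\;.
\]
Suppose that $b$ of the $\lfloor n/k\rfloor$ positive multiples of $k$ up to $n$ are not good. We apply this bound successively to the good ones, starting from $r=1$. With \eqref{e:lower}, we get
\[
1\le2^{-(\lfloor n/k\rfloor-b)}N^{3b}\lambda_1\;.
\]
Hence $b\ge n/(5k^2)$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:nongauss}]
Let $\alpha=2-\eta$. By Karamata's theorem, $\chi(L)\asymp L^\alpha\omega(L)$. There is therefore a constant $K$ such that, for every $M$, all large scales are $(K,\alpha,M)$-regular. The claim now follows from Theorem~\ref{th:count}, after halving $c_0$.
\end{proof}

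\section{Identification of the limits with canonical decay}\label{sec:limits}

It remains to show that regular scales with $\alpha=2$ are mostly Gaussian. We call a sequence of scales $L$ \emph{canonical} if they are $(K,2,M)$-regular with $K$ fixed and $M\to\infty$. Along a subsequence, $\mathsf G_L$ then converges weakly to a function $\Gamma\asymp|x|^{-1}$ on $\R^3$. In this section, integrals over the lattice $L^{-1}\Z^3$ give the mass $L^{-3}$ to each site.

\subsection{The two-point function}

\begin{lem}\label{le:rot}
The function $\Gamma$ is radial, and $|x|\Gamma(x)$ converges as $|x|\to\infty$.
\end{lem}

\begin{proof}
The model is reflection positive with respect to the lattice planes normal to $e_i$ and to $e_i\pm e_j$, and $\Gamma$ inherits this property. For each of the corresponding unit normals $e$, the transfer matrix construction \cite[Ch.~6]{GJ87} gives a positive measure $\pi$ on $\R_+\times e^\perp$ such that
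\[
\Gamma(te+y)=\int\exp(-Et+ik\cdot y)\,\pi(dE,dk)\;,\qquad t>0\;,\quad y\perp e\;.
\]
This is analytic in $\operatorname{Re}t>0$, and bounded there by $\Gamma(e\operatorname{Re}t)\lesssim1/\operatorname{Re}t$.

Fix $x_3$, and let $(e,e')$ be the frame $(e_1,e_2)$ rotated by a multiple of $\pi/4$. For $a,b>0$, set
\[
F(a,b)=\frac{ab}{(1+a)(1+b)}\,\Gamma(ae+be'+x_3e_3)\;.
\]
When one variable is positive, $F$ is analytic in the other one, and is bounded by $C/\varepsilon$ in the sector where the argument is less than $\frac\pi2-\varepsilon$ in modulus. We apply the flat tube theorem, which is the cross theorem \cite{JP11} for two strips, in the variables $\log a$ and $\log b$. It states that $F$ extends analytically, with the same bound, to $|\arg a|+|\arg b|<\frac\pi2-\varepsilon$.

Take now $(a,b)=r(\cos\vartheta,\sin\vartheta)$, where $r>0$ is fixed and $\vartheta=\vartheta_0+i\tau$ with $0<\vartheta_0<\frac\pi2$. Then
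\[
|\arg a|+|\arg b|=\arctan(\tan\vartheta_0\tanh|\tau|)+\arctan(\cot\vartheta_0\tanh|\tau|)<\frac\pi2\;.
\]
If $\vartheta_0\in[\frac\pi8,\frac{3\pi}8]$, this is at most $\frac\pi2-c\exp(-2|\tau|)$, and $|a|,|b|\gtrsim r$. The strips obtained from the different frames overlap and cover the plane. Thus $\vartheta\mapsto\Gamma(r\cos\vartheta,r\sin\vartheta,x_3)$ extends to an entire function which is $O(\exp(2|\operatorname{Im}\vartheta|))$. It has period $\pi/2$, so its Fourier series only contains the modes $\exp(4ik\vartheta)$. Shifting the contour of integration shows that the coefficients with $k\ne0$ vanish.

Hence $\Gamma$ is invariant under rotations about each coordinate axis, so it is radial. A radial and reflection positive two-point function has a K\"all\'en--Lehmann representation \cite[Ch.~6]{GJ87}. In three dimensions this reads $|x|\Gamma(x)=\int\exp(-m|x|)\,\pi_0(dm)$, for a positive measure $\pi_0$ on $\R_+$. In particular, $|x|\Gamma(x)$ is decreasing in $|x|$.
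\end{proof}

\subsection{The four-point function}

The next statement is a lattice version of Pohlmeyer's theorem. The positivity of $U$ allows us to avoid any analytic continuation of the four-point function.

\begin{lem}\label{le:pohl}
If $\mathsf G_L$ converges weakly to a multiple of $|x|^{-1}$ along a canonical sequence, then $g(L)\to0$.
\end{lem}

\begin{proof}
For $i\in\{1,2,3\}$, let $a_i$ be the uniform probability density on the cube of side $\varepsilon<1$ centred at $4ie_1$. Let $\mathcal T$ be the convex hull of these three cubes, and set $u_L(x)=U(x,a_1,a_2,a_3)$. Implicit constants in this proof do not depend on $\varepsilon$. We use the bound $U\le G\otimes G$, pairing $x$ with the cube furthest from it. It shows that along a subsequence, $u_L$ converges weakly to a function $u$ with $0\le u(x)\lesssim(1+|x|)^{-1}$.

Let $f$ be a test function whose support is strictly separated from $\mathcal T$ by a coordinate plane, and let $\Theta$ be the reflection in a nearest lattice plane. We have $-2U(\Delta f,a_1,a_2,a_3)=\scal{\sigma(\Delta f)\,O}$, where $O$ is the Wick product of the three variables $\sigma(a_i)$. By reflection positivity,
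\[
\scal{\sigma(\Delta f)\,O}^2\le\scal{\sigma(\Delta f)\,\sigma(\Theta\Delta f)}\,\scal{O^2}\;.
\]
The first factor tends to $0$, because $|x|^{-1}$ is harmonic away from the origin. The second one is bounded for fixed $\varepsilon$, by the Gaussian bound in \eqref{e:basic}. Hence $u$ is harmonic outside of $\mathcal T$. By the maximum principle, it is bounded by a multiple of the probability that Brownian motion hits the $\varepsilon$-neighbourhood of $\mathcal T$. Segments are polar in $\R^3$, so
\begin{equation}\label{e:tube}
\lim_{\varepsilon\to0}\limsup_LU(\one_V,a_1,a_2,a_3)=0\;.
\end{equation}

Let now $a,b,c,d$ be taken from $\{\one_V,a_1,a_2,a_3\}$, with no $a_i$ repeated. Write $\mu_{ab}$ and $v(c,d)$ for $\mu_{xy}$ and $v(z,t)$ integrated against these functions. We have $Ga\asymp1$ and $Gb\asymp1$ on $V$, as well as $v(c,d)\le(c,Gd)\lesssim1$. By \eqref{e:U} and \eqref{e:second},
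\[
U(\one_V,b,c,d)^2\lesssim\mu_{ab}\big[v(c,d)\,\ell(\one_V)\big]^2\le\mu_{ab}\big[v(c,d)^2\big]\,\mu_{ab}\big[\ell(\one_V)^2\big]\lesssim U(a,b,c,d)\;.
\]
Since $U$ is symmetric, three applications of this bound give $g(L)^8\lesssim U(\one_V,a_1,a_2,a_3)$. The claim now follows from \eqref{e:tube}.
\end{proof}

\begin{prop}\label{pr:mostly}
For every $K$ and $g_0,c_0>0$ there exists $M$ with the following property. If $2^j$ is $(K,2,M)$-regular, then there is some $1\le k\le M$ such that $g(2^i)>g_0$ for at most $c_0k/2$ of the integers $i\in[j,j+k)$.
\end{prop}

\begin{proof}
Otherwise, there is a canonical sequence of counterexamples $L=2^j$. We may assume that $\mathsf G_L\to\Gamma$, and that $g(2^iL)$ has a limit $g_i$ for every $i\ge1$. Then $g_i\ge g_0$ for infinitely many $i$. By Lemma~\ref{le:rot}, $2^i\Gamma(2^ix)$ converges to a positive multiple of $|x|^{-1}$ as $i\to\infty$. A diagonal extraction thus gives a canonical sequence of scales of the form $2^iL$, with a larger value of $K$, which satisfies the assumption of Lemma~\ref{le:pohl} and along which $g\ge g_0/2$. This is a contradiction.
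\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{th:eta}]
The sliding-scale infrared bound \cite[Thm~5.6]{ADC21} states that $\chi(L)/L^2\lesssim\chi(r)/r^2$ for $1\le r\le L$. The decreasing sequence $b_j=\min_{i\le j}4^{-i}\chi(2^i)$ therefore satisfies $b_j\asymp4^{-j}\chi(2^j)$.

We claim that there are constants $K$ and $C$ such that, for all $M$ and all $j\ge M'=M+C$,
\begin{equation}\label{e:reg}
b_{j+M'}\ge\tfrac12b_{j-M'}\qquad\Rightarrow\qquad2^j\text{ is }(K,2,M)\text{-regular}\;.
\end{equation}
Indeed, in that case $\chi(r)\asymp b_jr^2$ for $2^{j-M'}\le r\le2^{j+M'}$, with constants that do not depend on $M$. The required upper bounds follow from \eqref{e:doubling}. For the lower bound, let $r=|x|_\infty$ and let $A$ be a large constant. Then \eqref{e:MMS} gives
\[
A^3r^3\,\mathsf G(x)\gtrsim\chi(Ar)-\chi(3r)\gtrsim b_jr^2\;,
\]
which proves \eqref{e:reg}.

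For this $K$ and $\alpha=2$, let $g_0$ and $c_0$ be given by Theorem~\ref{th:count}. Choose $M$ large enough for both that theorem and Proposition~\ref{pr:mostly}. Let $I_n$ be the number of $1\le j\le n$ for which $2^j$ is not $(K,2,M)$-regular. We cover $[1,n]$ by consecutive intervals. If the first integer $j$ not yet covered is regular, we use the interval of Proposition~\ref{pr:mostly}, and otherwise we use $\{j\}$. This shows that at most $I_n+c_0(n+M)/2$ integers $j\le n$ satisfy $g(2^j)>g_0$. By Theorem~\ref{th:count},
\[
c_0n\le2I_n+c_0(n+M)/2\;,
\]
so that $I_n\ge c_0n/5$ for large $n$.

By \eqref{e:reg}, the sequence $b$ drops by a factor $2$ between $j-M'$ and $j+M'$ for each of these $j\ge M'$. Any given step belongs to at most $2M'$ of these windows. Hence $b_n\lesssim2^{-\eta n}$ with $\eta=c_0/(10M')$. This means that $\chi(L)\lesssim L^{2-\eta}$, and the theorem follows from the first bound in \eqref{e:doubling}.
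\end{proof}

\begin{thebibliography}{DHYZ25}
\small

\bibitem[Aiz82]{Aiz82} M.~Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. \emph{Comm. Math. Phys.} \textbf{86} (1982).

\bibitem[ADC21]{ADC21} M.~Aizenman and H.~Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. \emph{Ann. of Math.} \textbf{194} (2021).

\bibitem[ADS15]{ADS15} M.~Aizenman, H.~Duminil-Copin and V.~Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.} \textbf{334} (2015).

\bibitem[AF86]{AF86} M.~Aizenman and R.~Fern\'andez. On the critical behavior of the magnetization in high-dimensional Ising models. \emph{J. Stat. Phys.} \textbf{44} (1986).

\bibitem[AG83]{AG83} M.~Aizenman and R.~Graham. On the renormalized coupling constant and the susceptibility in $\phi^4_4$ field theory and the Ising model in four dimensions. \emph{Nuclear Phys. B} \textbf{225} (1983).

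\bibitem[BFS83]{BFS83} D.~Brydges, J.~Fr\"ohlich and A.~Sokal. A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories. \emph{Comm. Math. Phys.} \textbf{91} (1983).

\bibitem[BMS03]{BMS03} D.~Brydges, P.~Mitter and B.~Scoppola. Critical $(\Phi^4)_{3,\epsilon}$. \emph{Comm. Math. Phys.} \textbf{240} (2003).

\bibitem[CJN23]{CJN23} F.~Camia, J.~Jiang and C.~M.~Newman. Monotonicity of Ursell functions in the Ising model. \emph{Comm. Math. Phys.} \textbf{401} (2023).

\bibitem[CGW22]{CGW22} A.~Chandra, T.~Gunaratnam and H.~Weber. Phase transitions for $\phi^4_3$. \emph{Comm. Math. Phys.} \textbf{392} (2022).

\bibitem[DHYZ25]{DHYZ25} P.~Duch, M.~Hairer, J.~Yi and W.~Zhao. Ergodicity of infinite volume $\Phi^4_3$ at high temperature. arXiv:2508.07776.

\bibitem[DC22]{DC22} H.~Duminil-Copin. 100 years of the (critical) Ising model on the hypercubic lattice. \emph{Proceedings of the ICM} (2022).

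\bibitem[DCP24]{DCP24} H.~Duminil-Copin and R.~Panis. New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions. arXiv:2404.05700.

\bibitem[Dyn84]{Dyn84} E.~B.~Dynkin. Gaussian and non-Gaussian random fields associated with Markov processes. \emph{J. Funct. Anal.} \textbf{55} (1984).

\bibitem[Fr\"o82]{Fro82} J.~Fr\"ohlich. On the triviality of $\lambda\varphi^4_d$ theories and the approach to the critical point in $d\ge4$ dimensions. \emph{Nuclear Phys. B} \textbf{200} (1982).

\bibitem[FSS76]{FSS76} J.~Fr\"ohlich, B.~Simon and T.~Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} \textbf{50} (1976).

\bibitem[FG19]{FG19} M.~Furlan and M.~Gubinelli. Weak universality for a class of 3d stochastic reaction-diffusion models. \emph{Probab. Theory Related Fields} \textbf{173} (2019).

\bibitem[GJ87]{GJ87} J.~Glimm and A.~Jaffe. \emph{Quantum physics: a functional integral point of view}. 2nd ed., Springer, 1987.

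\bibitem[GMW23]{GMW23} P.~Grazieschi, K.~Matetski and H.~Weber. The dynamical Ising--Kac model in 3D converges to $\Phi^4_3$. arXiv:2303.10242.

\bibitem[GHS70]{GHS70} R.~Griffiths, C.~Hurst and S.~Sherman. Concavity of magnetization of an Ising ferromagnet in a positive external field. \emph{J. Math. Phys.} \textbf{11} (1970).

\bibitem[GPPS22]{GPPS22} T.~Gunaratnam, C.~Panagiotis, R.~Panis and F.~Severo. Random tangled currents for $\varphi^4$: translation invariant Gibbs measures and continuity of the phase transition. Preprint (2022).

\bibitem[HX18]{HX18} M.~Hairer and W.~Xu. Large-scale behavior of three-dimensional continuous phase coexistence models. \emph{Comm. Pure Appl. Math.} \textbf{71} (2018).

\bibitem[JP11]{JP11} M.~Jarnicki and P.~Pflug. \emph{Separately analytic functions}. EMS, 2011.

\bibitem[Lor53]{Lor53} G.~G.~Lorentz. An inequality for rearrangements. \emph{Amer. Math. Monthly} \textbf{60} (1953).

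\bibitem[MMS77]{MMS77} A.~Messager and S.~Miracle-Sol\'e. Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} \textbf{17} (1977).

\bibitem[New75]{New75} C.~M.~Newman. Inequalities for Ising models and field theories which obey the Lee--Yang theorem. \emph{Comm. Math. Phys.} \textbf{41} (1975).

\bibitem[OS75]{OS75} K.~Osterwalder and R.~Schrader. Axioms for Euclidean Green's functions II. \emph{Comm. Math. Phys.} \textbf{42} (1975).

\bibitem[Poh69]{Poh69} K.~Pohlmeyer. The Jost--Schroer theorem for zero-mass fields. \emph{Comm. Math. Phys.} \textbf{12} (1969).

\bibitem[Pol84]{Pol84} J.~Polchinski. Renormalization and effective Lagrangians. \emph{Nuclear Phys. B} \textbf{231} (1984).

\bibitem[Sim80]{Sim80} B.~Simon. Correlation inequalities and the decay of correlations in ferromagnets. \emph{Comm. Math. Phys.} \textbf{77} (1980).

\bibitem[SG73]{SG73} B.~Simon and R.~Griffiths. The $(\phi^4)_2$ field theory as a classical Ising model. \emph{Comm. Math. Phys.} \textbf{33} (1973).

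\bibitem[Sla18]{Sla18} G.~Slade. Critical exponents for long-range $O(n)$ models below the upper critical dimension. \emph{Comm. Math. Phys.} \textbf{358} (2018).

\bibitem[Tch80]{Tch80} A.~H.~Tchen. Inequalities for distributions with given marginals. \emph{Ann. Probab.} \textbf{8} (1980).

\end{thebibliography}

\end{document}
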